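\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}

\title{Level sets of Sobolev mappings with integrable distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Zo}{\mathcal{Z}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
Let $f\in W^{1,n}_{\loc}$, $n\ge3$, be a nonconstant mapping with inner
distortion in $L^p$ and outer distortion in $L^q$. We show that these
assumptions force $f$ to be open, or to have discrete level sets, exactly when
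$\max\{p,q\}>n-1$ or $1/p+1/q<n/(n-1)$. In particular, $n-1$ is the critical
exponent for the inner distortion, and the openness assertion of the
Iwaniec--\v Sver\'ak conjecture is false.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain. Mal\'y, Swanson and Ziemer \cite{MSZ}
found conditions under which a Sobolev mapping $f:\Omega\to\R^m$ satisfies
Federer's coarea formula
\[
\int_E|J_mf(x)|\,dx=\int_{\R^m}\hm^{n-m}(E\cap f^{-1}(y))\,dy .
\]
When $m=n$ and the Jacobian is integrable, the formula shows that almost every
level set is finite. It says nothing about a prescribed level set. In function
theory and nonlinear elasticity one needs to know that $f$ is \emph{discrete},
meaning that every level set consists of isolated points, and that $f$ is
\emph{open}. The estimate behind the borderline case of \cite{MSZ} comes from
work of Hencl and Mal\'y \cite{HM} on this problem. Our objective is to solve
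the problem on the Lebesgue scale.

We say that $f\in W^{1,n}_{\loc}(\Omega;\R^n)$ has \emph{finite distortion} if
$J=\det Df\ge0$ a.e.\ and $Df=0$ a.e.\ on $\{J=0\}$. Its outer and inner
distortions are
\[
K_O=\frac{|Df|^n}{J},\qquad K_I=\frac{|\adj Df|^n}{J^{n-1}},
\]
where we use the operator norm and set $K_O=K_I=1$ on $\{J=0\}$.

Reshetnyak \cite{Re} proved that a nonconstant mapping of bounded distortion is
discrete and open. Iwaniec and \v Sver\'ak \cite{IS} showed that $K_O\in L^1$
suffices in the plane, and conjectured that $K_O\in L^{n-1}$ suffices in general.
An example of Ball \cite{B} excludes smaller exponents. Iwaniec and Martin
\cite{IM} proposed the stronger conjecture that $K_I\in L^1$ is enough.

Following work of Heinonen and Koskela \cite{HeK}, Villamor and Manfredi
\cite{VM} obtained discreteness and openness when $K_O\in L^q$, $q>n-1$. For
mappings whose level sets have compact components, the case $K_O\in L^{n-1}$ was
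treated in \cite{HM,HK1} and the case $K_I\in L^1$ by Rajala \cite{R2}. Rajala
\cite{R1} also showed that $K_O\in L^{n-1}$ suffices if in addition $K_I\in L^p$
for some $p>1$. Then Hencl and Rajala \cite{HR} found, for $n\ge3$, a Lipschitz
mapping with $K_O\in L^{n-1}$ which is not discrete. To our knowledge the
openness half of the conjecture, and the correct exponent for the inner
distortion, have remained unsettled. See \cite{HK2} for an account of the
subject.

The following theorem answers both questions.

\begin{theorem}\label{t:main}
Suppose that $n\ge3$ and $0<p,q\le\infty$. Consider all nonconstant mappings of
finite distortion $f\in W^{1,n}_{\loc}(\Omega;\R^n)$, on domains
$\Omega\subset\R^n$, for which $K_I\in L^p_{\loc}$ and $K_O\in L^q_{\loc}$. The
following are equivalent:
\begin{enumerate}[\rm(i)]
\item all these mappings are discrete;
\item all these mappings are open;
\item $\max\{p,q\}>n-1$, \ or \ $\dfrac1p+\dfrac1q<\dfrac n{n-1}$.
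\end{enumerate}
\end{theorem}

The sufficiency of (iii) contains the theorems of \cite{VM} and \cite{R1} quoted
above. It also shows that $K_I\in L^p_{\loc}$, $p>n-1$, is enough by itself; those
theorems give this only for $p\ge(n-1)^2$. The necessity of (iii) follows from
examples on the whole critical line.

\begin{theorem}\label{t:example}
Suppose that $n\ge3$, that $1\le p,q\le n-1$, and that $1/p+1/q=n/(n-1)$. Then
there is a Lipschitz mapping $f$ of a cylinder $\Omega\subset\R^n$ into $\R^n$,
with $J>0$ a.e.\ and
\[
\int_\Omega\bigl(K_I^p+K_O^q\bigr)\,dx<\infty,
\]
which maps the axis of $\Omega$ to $0$ and omits a sequence of values tending
to $0$.
\end{theorem}

The choice $p=1$, $q=n-1$ disproves the openness assertion in the conjectures of
\cite{IS} and \cite{IM}. Strictly beyond the critical line, with $p,q<n-1$, the
failure of discreteness can already be obtained by changing the rates in the
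construction of \cite{HR}, and we claim no novelty for it.

The proof of sufficiency has two parts. In Sections \ref{s:count} and
\ref{s:crit} we use the area and coarea formulas to count the points of
$f^{-1}(0)$, and reduce discreteness to the integrability of
$K_I\log^{n-1+\eps}(1/|f|)$ over enough spheres. The counting lemma is a
quantitative relative of the theorem of \cite{R2}, and the integral estimates are
of the kind used in \cite{VM,OZ}. In Section \ref{s:appl} we verify this
integrability. There we use the idea of Bella and Sch\"affner \cite{BS1,BS2} of
combining adapted radial cutoff functions with the Sobolev inequality on spheres,
and the lemma of Bombieri and Giusti \cite{BG}. Indeed, away from $f^{-1}(0)$ the
function $\log|f|$ formally solves an equation of $n$-Laplace type with
ellipticity bounds $1/K_O$ and $K_I$, and the second inequality in (iii) is the
Bella--Sch\"affner condition for that equation.

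The examples are built in Sections \ref{s:zorich} and \ref{s:ex}. As in
\cite{HR}, they wind ever faster near the axis. We add two devices. A homotopy
between Zorich mappings with different period lattices gains the logarithm needed
on the critical line. A surgery on thin tubes then removes values from the image.

\section{Preliminaries}

We write $B_r$ for the open ball of radius $r$ about the origin,
$S_r=\partial B_r$, and $|E|$ for Lebesgue measure. Positive constants $c$ and $C$
may change from line to line. A \emph{cutoff function} is a compactly supported
Lipschitz function with values in $[0,1]$.

Until the end of Section \ref{s:appl}, $f\in W^{1,n}_{\loc}(\Omega;\R^n)$ has
finite distortion. Such a mapping has a continuous representative
\cite[Chapter 2]{HK2}, which we always use, and we put $Z=f^{-1}(0)$. Comparison
of singular values gives
\begin{equation}\label{e:KK}
K_I\le K_O^{n-1},\qquad K_O\le K_I^{n-1}.
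\end{equation}

Up to a null set, $\Omega$ is a countable union of sets on which $f$ is Lipschitz
\cite[Lemma 3.2]{MSZ}. The area formula therefore provides a Borel set
$\Omega_0$, of full measure in $\{J>0\}$, such that
\begin{equation}\label{e:area}
\int_\Omega\psi\,g(f)\,J\,dx=\int_{\R^n}g\,N_\psi\,dy,
\qquad N_\psi(y)=\sum_{x\in\Omega_0\cap f^{-1}(y)}\psi(x),
\end{equation}
for all nonnegative Borel functions $\psi$ and $g$. In particular $J=0$ a.e.\ on
the preimage of a null set.

If $X\in C^1(\R^n;\R^n)$, then $\dv(\adj Df\;X(f))=(\dv X)(f)\,J$ in the sense of
distributions. This is Piola's identity when $f$ is smooth, and it follows in
general by mollification. Hence every cutoff function $\eta$ in $\Omega$ satisfies
\begin{equation}\label{e:div}
\Bigl|\int\eta^n(\dv X)(f)\,J\,dx\Bigr|
\le n\int\eta^{n-1}|\nabla\eta|\,|X(f)|\,K_I^{1/n}J^{1-1/n}\,dx .
\end{equation}

To a set $E\subset(a,b)$ of positive measure, $0<a<b$, we associate the cutoff
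function
\[
\eta_E(x)=|E\cap(|x|,b)|\,/\,|E| .
\]
It equals $1$ on $B_a$ and $0$ outside $B_b$. Almost everywhere,
$|\nabla\eta_E(x)|$ equals $1/|E|$ if $|x|\in E$ and $0$ otherwise.

We also need a standard iteration lemma \cite[Lemma 6.1]{G}.

\begin{lemma}\label{l:iter}
Let $Y\ge0$ be bounded on $[a_0,b_0]$ and let $0<\vartheta<1$, $\gamma>0$. If
$Y(a)\le\vartheta Y(b)+A(b-a)^{-\gamma}$ whenever $a_0\le a<b\le b_0$, then
$Y(a_0)\le C(\vartheta,\gamma)A(b_0-a_0)^{-\gamma}$.
\end{lemma}

\section{Counting the points of a level set}\label{s:count}

In this section we bound the size of one level set by the average size of the
neighboring ones.

\begin{lemma}\label{l:count}
Suppose that $K_I\in L^1_{\loc}$ and that $V\subset\Omega$ is open. Then
\[
\hm^0(V\cap\partial Z)\le\liminf_{r\to0}\frac1{|B_r|}\int_{V\cap\{|f|<r\}}J\,dx .
\]
\end{lemma}

\begin{proof}
Let $x_0\in V\cap\partial Z$, let $\eta$ be a cutoff function in $V$ equal to $1$
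on a ball $B$ about $x_0$, and put $N=N_{\eta^n}\in L^1(\R^n)$. We show that
\begin{equation}\label{e:one}
\liminf_{r\to0}\frac1{|B_r|}\int_{B_r}N\,dy\ge1 .
\end{equation}
Finitely many points admit such cutoff functions with disjoint supports, so the
lemma follows from \eqref{e:one} and \eqref{e:area}.

Let $\psi=K_I|\nabla\eta|^n/J$ on $\Omega_0$ and $\psi=0$ elsewhere, and put
$g=N_\psi^{1/n}$. By \eqref{e:area}, $g\in L^n(\R^n)$. The integrand on the right
of \eqref{e:div} equals $\eta^{n-1}\psi^{1/n}|X(f)|J$. Applying \eqref{e:area} to
both sides, and H\"older's inequality to the sum over each level set, we get
\[
\Bigl|\int N\dv X\,dy\Bigr|\le n\int|X|\,N^{1-1/n}g\,dy,
\qquad X\in C^1_c(\R^n;\R^n).
\]
Thus $N\in W^{1,1}(\R^n)$ and $|\nabla N|\le nN^{1-1/n}g$. Differentiating
$(N+\tau)^{1/n}$ and letting $\tau\to0$ shows that $v=N^{1/n}$ belongs to
$W^{1,n}(\R^n)$.

Since $x_0\in\partial Z$, the number $t_0=\sup_B|f|$ is positive. Let
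$A\subset(0,t_0)$ be a Borel set of radii $t$ such that $v<1$ at
$\hm^{n-1}$-a.e.\ point of $S_t$. As $v\ge1$ on $f(B\cap\Omega_0)$, formula
\eqref{e:area} shows that $J=0$ a.e.\ on $B\cap\{|f|\in A\}$. Because $f$ has
finite distortion, $\nabla|f|=0$ a.e.\ on this set. The coarea formula for scalar
Sobolev functions \cite[Theorem 1.1]{MSZ} now gives
\[
\hm^{n-1}(B\cap\{|f|=t\})=0\quad\text{for a.e.\ }t\in A .
\]
But each of these sets separates $B$, and so has positive $\hm^{n-1}$ measure.
Therefore $|A|=0$.

Consequently the essential supremum of $v$ on $S_t$ is at least $1$ for a.e.\
$t<t_0$. The embedding $W^{1,n}(S_t)\subset C(S_t)$ yields
\[
(1-v)_+^n\le Ct\int_{S_t}|\nabla v|^n\,d\hm^{n-1}\quad\text{a.e.\ on }S_t .
\]
Hence $\int_{B_r}(1-v)_+^n\le Cr^n\int_{B_r}|\nabla v|^n=o(r^n)$, which implies
\eqref{e:one}.
\end{proof}

\section{A general criterion for discreteness}\label{s:crit}

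We study $f$ near a point of $\Omega\cap\partial Z$. After a translation and a
dilation of the domain we may assume that
\begin{equation}\label{e:normal}
0\in\partial Z,\qquad\overline B_2\subset\Omega,\qquad|f|<1/e\ \text{ on }B_2 .
\end{equation}
On $B_2$ we put $U=\log(1/|f|)\in(1,\infty]$ and $\J=J/|f|^n$, with $\J=0$ on $Z$.

Let $\phi\ge0$ be nonincreasing, continuous and piecewise $C^1$ on $[1,\infty)$,
and zero for large arguments. The field $X(y)=\phi(\log(1/|y|))\,y/|y|^n$ has
divergence $|\phi'(\log(1/|y|))|/|y|^n$. So for a cutoff function $\eta$ in $B_2$,
\eqref{e:div} gives
\begin{equation}\label{e:phi}
\int\eta^n|\phi'(U)|\,\J\,dx
\le n\int\phi(U)\,\eta^{n-1}|\nabla\eta|\,K_I^{1/n}\J^{1-1/n}\,dx .
\end{equation}
The corners of $\phi$ are handled by approximation, since $J=0$ a.e.\ on each
level set of $U$.

\begin{lemma}\label{l:cacc}
Suppose that \eqref{e:normal} holds, that $0\le s<n-1$, and that $T>1$. Then
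\[
\int_{\{U<T\}}\eta^nU^{s-n}\J\,dx
\le\Bigl(\frac n{n-1-s}\Bigr)^n\int_{\{U<T\}}K_IU^s|\nabla\eta|^n\,dx .
\]
\end{lemma}

\begin{proof}
Use \eqref{e:phi} with $\phi(U)=(U^{s-n+1}-T^{s-n+1})_+$, which is at most
$U^{s/n}(U^{s-n})^{1-1/n}$, and apply H\"older's inequality. The integral on the
left is finite, so it can be absorbed.
\end{proof}

\begin{theorem}\label{t:crit}
Suppose that \eqref{e:normal} holds, that $K_I\in L^1_{\loc}$, and that for some
$\eps>0$
\begin{equation}\label{e:crit}
\int_{S_t}K_IU^{n-1+\eps}\,d\hm^{n-1}<\infty
\end{equation}
for a set of radii $t\in(0,1)$ of positive measure. Then the origin is an isolated
point of $Z$, and $f$ maps each of its neighborhoods onto a neighborhood of $0$.
\end{theorem}

\begin{proof}
We may assume that $\eps\le1$; put $\tau=\eps/(n-1)$. Choose $a>0$ and a set
$E\subset(a,1)$ of positive measure on which the integrals \eqref{e:crit} are
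bounded. For $\eta=\eta_E$ we have
\[
I_1=\int K_IU^{(n-1)(1+\tau)}|\nabla\eta|^n\,dx<\infty .
\]
Lemma \ref{l:cacc} with $s=n-1-\tau$ and $T\to\infty$ shows that
$I_2=\int\eta^nU^{-1-\tau}\J\,dx$ is finite too. If $\phi\le1$, the right side of
\eqref{e:phi} is at most $nI_1^{1/n}I_2^{1-1/n}$. Let $\phi$ decrease linearly
from $1$ to $0$ on $[T,T+1]$. Then
\[
\int_{B_a\cap\{T<U<T+1\}}J\,dx\le Ce^{-nT},\qquad T\ge1 .
\]
Summing over $T,T+1,\dots$ gives $\int_{B_a\cap\{|f|<r\}}J\le Cr^n$ for small $r$.
By Lemma \ref{l:count}, $B_a\cap\partial Z$ is finite. A finite set does not
separate $B_a$, and $B_a\not\subset Z$. Hence $B_a\cap Z$ is finite.

For all small $b$ we therefore have $0\notin f(S_b)$. If $r$ is small, the degree
of $f|_{B_b}$ is constant on $B_r$ and equals
$|B_r|^{-1}\int_{B_b\cap\{|f|<r\}}J$. This is positive by Lemma \ref{l:count}, so
$B_r\subset f(B_b)$.
\end{proof}

\begin{cor}\label{c:crit}
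Suppose that $f$ is nonconstant and that, for every $y\in\R^n$, Theorem
\ref{t:crit} applies to $f-y$ at every point of $\Omega\cap\partial f^{-1}(y)$.
Then $f$ is discrete and open.
\end{cor}

\begin{proof}
Every boundary point of $f^{-1}(y)$ in $\Omega$ is isolated in $f^{-1}(y)$. The
interior of $f^{-1}(y)$ is therefore closed in $\Omega$, hence empty. So the
conclusions of Theorem \ref{t:crit} hold at every point of $\Omega$.
\end{proof}

\section{Application of the general criterion}\label{s:appl}

\begin{proof}[Proof that {\rm(iii)} implies {\rm(i)} and {\rm(ii)} in Theorem
\ref{t:main}]
We may assume that
\begin{equation}\label{e:pq}
1<p,q<\infty,\qquad\frac1p+\frac1q<\frac n{n-1}.
\end{equation}
Indeed, if $q>n-1$ we may take $q$ finite and, by \eqref{e:KK}, $p=q/(n-1)$. The
case $p>n-1$ is symmetric, and if $p,q\le n-1$ then (iii) implies \eqref{e:pq}. By
Corollary \ref{c:crit} it is enough to verify \eqref{e:crit} under the
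normalization \eqref{e:normal}.

Put $r=nq/(q+1)>1$, $p'=p/(p-1)$ and $\ell=np'$. The second condition in
\eqref{e:pq} says precisely that $1/\ell>1/r-1/(n-1)$. Hence $W^{1,r}(S_t)$ embeds
in $L^{\ell_1}(S_t)$ for some finite $\ell_1>\ell$. By interpolation there is
$\vartheta\in(0,1)$ such that
\begin{equation}\label{e:interp}
\|v\|_{L^\ell(S_t)}\le
C\|v\|_{W^{1,r}(S_t)}^\vartheta\|v\|_{L^1(S_t)}^{1-\vartheta},
\qquad\tfrac12\le t\le1 .
\end{equation}
Fix $\sigma_0<1-1/n$ with $\sigma_0\ell_1>(n-1)p'$. We claim that
\begin{equation}\label{e:claim}
U^{\sigma_0}\in W^{1,r}(B_{1/2}).
\end{equation}
Granting this, $U\in L^{\sigma_0\ell_1}(S_t)$ and $K_I\in L^p(S_t)$ for a.e.\
$t<1/2$, and \eqref{e:crit} follows from H\"older's inequality.

Let $U_T=\min\{U,T\}\in W^{1,n}(B_2)$, let $0<\sigma\le\sigma_0$, and let
$\frac12\le a<b\le1$. Constants below may depend on $f$, but not on $T$, $\sigma$,
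$a$ or $b$.

\emph{Step 1: a reverse H\"older inequality.}
Put $v=U_T^\sigma$ and $Y(a)=\|v\|_{W^{1,r}(B_a)}$. Almost everywhere we have
$|\nabla v|^n\le K_OU^{n\sigma-n}\J$ on $\{U<T\}$ and $\nabla v=0$ elsewhere.
H\"older's inequality and Lemma \ref{l:cacc} with $s=n\sigma$ give, for
$E\subset(a,b)$,
\begin{align*}
\|\nabla v\|_{L^r(B_a)}^n
&\le\|K_O\|_{L^q(B_1)}\int_{B_a}\frac{|\nabla v|^n}{K_O}\,dx
\le C\int K_Iv^n|\nabla\eta_E|^n\,dx\\
&\le C|E|^{-n}\int_E\|K_I\|_{L^p(S_t)}\|v\|_{L^\ell(S_t)}^n\,dt .
\end{align*}
Let $E$ consist of those $t\in(a,b)$ for which the integral over $S_t$ of each of
the three functions $K_I^p$, $v^r+|\nabla v|^r$ and $v$ is at most $4/(b-a)$ times
its integral over $B_b$. Then $|E|\ge(b-a)/4$, and \eqref{e:interp} yields
\[
\|\nabla v\|_{L^r(B_a)}\le
C(b-a)^{-C}\,Y(b)^\vartheta\|v\|_{L^1(B_b)}^{1-\vartheta}.
\]
By the inequalities of Poincar\'e and Young,
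$Y(a)\le\frac12Y(b)+C(b-a)^{-C}\|v\|_{L^1(B_b)}$. Lemma \ref{l:iter} gives
\begin{equation}\label{e:Y}
\|U_T^\sigma\|_{W^{1,r}(B_a)}\le C(b-a)^{-C}\|U_T^\sigma\|_{L^1(B_b)} .
\end{equation}
The left side controls the norm in $L^\chi(B_a)$, $\chi=n/(n-1)$. Apply this with
the exponents $\sigma\chi^i$, $i=0,1,\dots$, decreasing the radius by
$2^{-i-1}(b-a)$ at step $i$. Since $\sum(i+1)\chi^{-i}<\infty$, we obtain
\begin{equation}\label{e:rh}
\|U_T\|_{L^{\sigma_0}(B_a)}\le
\bigl(C(b-a)^{-C}\bigr)^{1/\sigma}\|U_T\|_{L^\sigma(B_b)},
\qquad\sigma=\sigma_0\chi^{-k},\quad k\ge1 .
\end{equation}

\emph{Step 2: the logarithm.}
Lemma \ref{l:cacc} with $s=0$ shows in the same way that $\nabla\log U_T$ is
bounded in $L^r(B_1)$. As $0\in\partial Z$, the function $U$ is bounded on some
ball contained in $B_1$. The Poincar\'e inequality gives
\begin{equation}\label{e:log}
\int_{B_1}\log U_T\,dx\le C .
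\end{equation}

\emph{Step 3: the Bombieri--Giusti argument.}
Let $\Psi(a)=\log^+\|U_T\|_{L^{\sigma_0}(B_a)}$, and suppose that $P=\Psi(b)$
exceeds a large constant. We can then choose $\sigma=\sigma_0\chi^{-k}\le\sigma_0/2$
with $\log P\le\sigma P\le\chi\log P$. By \eqref{e:log}, the set where
$\log U_T>P/2$ has measure at most $C/P$ in $B_b$. Using H\"older's inequality on
this set,
\[
\int_{B_b}U_T^\sigma\,dx\le Ce^{\sigma P/2}+e^{\sigma P}(C/P)^{1/2}
\le Ce^{\sigma P}P^{-1/2}.
\]
Thus \eqref{e:rh} gives
\[
\log\|U_T\|_{L^{\sigma_0}(B_a)}\le
P+\sigma^{-1}\log\bigl(C(b-a)^{-C}P^{-1/2}\bigr).
\]
If $P^{1/4}\ge C(b-a)^{-C}$, the right side is at most $(1-\frac1{4\chi})P$. Since
$\Psi(a)\le\Psi(b)$ always, in all cases
\[
\Psi(a)\le\Bigl(1-\frac1{4\chi}\Bigr)\Psi(b)+C(b-a)^{-C}.
\]
Lemma \ref{l:iter} shows that $\Psi(3/4)\le C$. By \eqref{e:Y}, the functions
$U_T^{\sigma_0}$ are bounded in $W^{1,r}(B_{1/2})$. Letting $T\to\infty$ proves
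\eqref{e:claim}.
\end{proof}

The criterion also applies to the energies of nonlinear elasticity, which control
a negative power of the Jacobian. No boundary condition is needed, in contrast
with the invertibility theorems of \cite{B}.

\begin{cor}
Suppose that $f\in W^{1,n}_{\loc}(\Omega;\R^n)$, that $J>0$ a.e.\ and
$J^{-\gamma}\in L^1_{\loc}$ for some $\gamma>0$, and that $K_I\in L^p_{\loc}$ for
some $p>1$. Then $f$ is discrete and open.
\end{cor}

\begin{proof}
Assume \eqref{e:normal}. Here $|Z|=0$, and Lemma \ref{l:cacc} with $s=0$ gives
$Je^{nU}U^{-n}\in L^1(B_1)$. By H\"older's inequality
$(e^{nU}U^{-n})^{\gamma/(1+\gamma)}\in L^1(B_1)$. So all powers of $U$ are
integrable and \eqref{e:crit} holds.
\end{proof}

\section{Zorich mappings}\label{s:zorich}

We use coordinates $(z_0,\dots,z_k)$ on $\R^{k+1}\supset\Sph^k$, $k\ge1$. In every
dimension $R$ denotes the reflection $z_1\mapsto-z_1$, and
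$\Sph^k_\pm=\Sph^k\cap\{\pm z_1\ge0\}$.

We recall the construction of Zorich \cite{Z}. The formula
\[
\Zo_k(\xi)=\Bigl(\cos\frac{\pi|\xi|_\infty}2,\
\frac\xi{|\xi|}\sin\frac{\pi|\xi|_\infty}2\Bigr)
\]
defines a bi-Lipschitz map of $[-1,1]^k$ onto the hemisphere $\{z_0\ge0\}$ of
$\Sph^k$. Extend it to $\R^k$ so that reflection in any hyperplane $\{\xi_j=l\}$,
$l$ odd, corresponds to $z_0\mapsto-z_0$. Let $\mathcal G_k$ be the group of
products of an even number of these reflections. Then $\Zo_k$ induces a
bi-Lipschitz homeomorphism of $\R^k/\mathcal G_k$ onto $\Sph^k$. Its Jacobian has
constant sign and is bounded away from zero, and it commutes with signed
permutations of the coordinates $1,\dots,k$.

From now on $n\ge3$. Define $G:\Sph^{n-2}\times\R\to\Sph^{n-1}$ by
$G(\Zo_{n-2}(\xi),a)=\Zo_{n-1}(\xi,a)$. Then
\begin{equation}\label{e:G}
G(R\theta,a)=RG(\theta,a),\qquad
G(\Sph^{n-2}_\pm\times\R)\subset\Sph^{n-1}_\pm,\qquad
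G(\theta,0)=(\theta,0).
\end{equation}
Also, $G$ maps $\Sph^{n-2}\times(0,1)$ injectively into $\{z_{n-1}>0\}$.

The next lemma trades oscillation in $a$ for oscillation in $\theta$. The maps
$W_j$ in its proof are of Latt\`es type, cf.\ \cite{M}.

\begin{lemma}\label{l:Gamma}
There is a locally Lipschitz map
$\Gamma:[0,\infty)\times\Sph^{n-2}\times\R\to\Sph^{n-1}$ with
$\Gamma(0,\cdot,\cdot)=G$ such that, at a.e.\ point $(\kappa,\theta,a)$,
\[
d\Gamma=A\bigl(e^\kappa d\theta,\ e^{-(n-2)\kappa}da\bigr)+\Gamma_\kappa\,d\kappa .
\]
Here $A$ is a linear isomorphism whose determinant has a fixed sign, and
$|A|+|A^{-1}|+|\Gamma_\kappa|\le C(n)$.
\end{lemma}

\begin{proof}
Multiplication of the $j$th coordinate by $3$ conjugates $\mathcal G_{n-1}$ into
itself. It therefore induces, through $\Zo_{n-1}$, a Lipschitz map $W_j$ of
$\Sph^{n-1}$ with Jacobian at least $c$. For $1\le j\le n-2$ and $0\le\tau\le1$ let
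$O_{j,\tau}$ be the rotation by the angle $\pi\tau/2$ in the $(z_j,z_{n-1})$-plane.
The maps $W_{j,\tau}=O_{j,\tau}W_{n-1}O_{j,\tau}^{-1}$ join $W_{n-1}$ to $W_j$. Put
$V_\tau=W_{1,\tau}\circ\dots\circ W_{n-2,\tau}$. Then $V_\tau(z)$ is Lipschitz in
$(\tau,z)$, each $V_\tau$ has Jacobian at least $c$, and
\[
V_0\Zo_{n-1}(\xi,a)=\Zo_{n-1}(\xi,3^{n-2}a),\qquad
V_1\Zo_{n-1}(\xi,a)=\Zo_{n-1}(3\xi,a).
\]
For $\kappa=(k+\tau)\log3$, $k=0,1,\dots$, set
\[
\Gamma(\kappa,\Zo_{n-2}(\xi),a)
=V_\tau\Zo_{n-1}\bigl(3^k\xi,\ 3^{-(k+1)(n-2)}a\bigr).
\]
This does not depend on the choice of $\xi$, and the definitions agree at the
multiples of $\log3$. The bounds follow from the chain rule.
\end{proof}

We also need a way to split the closed unit ball $\mathbb B$ of $\R^{k+1}$ into
two copies of itself. There are orientation preserving bi-Lipschitz embeddings
$h_\pm:\mathbb B\to\mathbb B$ such that
\begin{enumerate}[(a)]
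\item their images cover $\mathbb B$ and meet exactly in
$h_+(\Sph^k_-)=h_-(\Sph^k_+)$;
\item $h_+(z)=h_-(Rz)$ for $z\in\Sph^k_-$, and $h_\pm$ is the identity on
$\Sph^k_\pm$;
\item $h_+$ is the identity on $\{|z|\le1/4\}$.
\end{enumerate}
To obtain them, take a bi-Lipschitz map $h$ of $\mathbb B$ onto the half ball
$\{z_1\ge0\}$ which fixes $\Sph^k_+$ and is the translation by $e_1/2$ on
$\{|z|\le1/4\}$. Follow both $h$ and $RhR$ by a diffeomorphism of $\mathbb B$ which
fixes the boundary and undoes that translation. We use the same symbols $h_\pm$ in
$\R^{n-1}$ and in $\R^n$.

\section{Examples on the critical line}\label{s:ex}

In this section we prove Theorem \ref{t:example}. Write $q=(n-1)/\alpha$ and
$p=(n-1)/(n-\alpha)$, where $1\le\alpha\le n-1$, and let
$\beta=(\alpha-1)/(n-2)\in[0,1]$. For a mapping $g$ with nonzero Jacobian put
$\K(g)=K_I^p+K_O^q$, computed with $|\det Dg|$ in place of $J$.

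Our domain is the cylinder
\[
\Omega=\{(w,s)\in\R^{n-1}\times\R:\ |w|<\rho_0,\ 0<s<1\},
\]
with $\rho_0$ small. Write $w=\rho\theta$, $\theta\in\Sph^{n-2}$, and introduce the
following functions of $\rho$:
\begin{gather*}
t=\log\frac1\rho,\qquad H=\frac1{\rho t},\qquad
\lambda=\begin{cases}H^\beta&\text{if }\beta>0,\\ 2t&\text{if }\beta=0,\end{cases}\\
L=\log\lambda,\qquad\mu=\rho|\lambda'|,\qquad\nu=\rho\lambda L .
\end{gather*}
Both $H$ and $\lambda$ increase to infinity as $\rho$ decreases to $0$. If
$\beta>0$ then $\mu\approx H^\beta$ and $\nu\approx H^{\beta-1}$. If $\beta=0$ then
$\mu=2$ and $\nu=2L/H$. In either case, for $\rho<\rho_0$,
\begin{gather}
\lambda\ge2t,\qquad c\le\mu\le C\lambda,\qquad\nu\le C,\qquad
L\le Ct,\qquad\frac{dL}{dt}\ge\frac ct,\label{e:par}\\
\mu^{n-1}/\nu\le CH^\alpha,\qquad\mu/\nu^{n-1}\le CH^{n-\alpha}.\notag
\end{gather}
It follows that
\begin{equation}\label{e:KH}
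\K(g)\le CH^{n-1}
\end{equation}
whenever the singular values of $Dg$ are comparable, up to a common factor, to
$(\mu,1,\dots,1,\nu)$ or to $(1,\dots,1,\nu)$. Observe that
$H^{n-1}dw=t^{1-n}\,dt\,d\theta$. This measure is finite because $n\ge3$.

Put $\delta=1/(4n^3)$, $u_i=4^iL(\rho_0)$, $U_i=e^{u_i}$ and $\eps_i=e^{-U_i}$. For
$u\ge u_0$, $\kappa\ge0$ and $\theta\in\Sph^{n-2}$ define
\[
Q(u,\kappa,\theta)=e^{-U}\,\Gamma(\tilde\kappa,\theta,a),
\]
where
\[
U=e^u,\qquad a=U\bigl(e^{(n-2)\kappa}-1\bigr),\qquad
\tilde\kappa=\min\Bigl\{\kappa,\ \min_{i\ge1}|U-U_i|\Bigr\}.
\]
The map $Q$ is locally Lipschitz. The truncation of $\kappa$ makes $\Gamma$ equal
to $G$ on the levels $u=u_i$, where the surgery will take place.

\begin{lemma}\label{l:model}
Let $D\subset\Omega\setminus\{w=0\}$ be an open set described by an interval of
values of $L$ for each $s$. Suppose that $\kappa=\kappa(L,s)$ is smooth there and
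that, with $u=L+\kappa$,
\[
0<\kappa\le\delta u,\qquad|\partial_L\kappa|\le\tfrac12,\qquad
cL\le\partial_s\kappa\le CL .
\]
Then $g=Q(u,\kappa,\theta)$ satisfies $|Dg|\le C$. Its Jacobian is a.e.\ nonzero,
with a sign that depends neither on the point nor on the function $\kappa$, and
\[
\int_{D\cap\{u\ge u_i\}}\K(g)\,dx\le C/u_i,\qquad i\ge0 .
\]
\end{lemma}

\begin{proof}
For linear maps write $\omega\sim\omega'$ if $\omega=E\omega'$ with
$|E|+|E^{-1}|\le C$. Consider
\[
\omega=\bigl(dU,\ e^\kappa d\theta,\ e^{-(n-2)\kappa}da\bigr),\qquad
\tilde\omega=\bigl(dU,\ e^{\tilde\kappa}d\theta,\ e^{-(n-2)\tilde\kappa}da\bigr).
\]
We have
\begin{equation}\label{e:da}
e^{-(n-2)\kappa}da=\bigl(1-e^{-(n-2)\kappa}\bigr)\,dU+(n-2)U\,d\kappa .
\end{equation}
Since $u=L+\kappa$ and $U=e^\kappa\lambda$, this gives
\begin{equation}\label{e:omega}
\omega\sim(U\,du,\ e^\kappa d\theta,\ U\,d\kappa)
\sim(U\,dL,\ e^\kappa d\theta,\ UL\,ds)
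=e^\kappa(d\lambda,\ d\theta,\ \lambda L\,ds).
\end{equation}
The last map has singular values $e^\kappa\rho^{-1}(\mu,1,\dots,1,\nu)$.

Near almost every point, either $\tilde\kappa=\kappa$ or
$d\tilde\kappa=\pm dU$. In both cases $(\tilde\kappa,\theta,a)$ are local
coordinates, so Lemma \ref{l:Gamma} and the chain rule give, a.e.,
\[
e^UDg=-\Gamma\,dU+A\bigl(e^{\tilde\kappa}d\theta,\
e^{-(n-2)\tilde\kappa}da\bigr)+\Gamma_\kappa\,d\tilde\kappa .
\]
The first term is normal to $\Sph^{n-1}$ and the other two are tangent to it. If
$d\tilde\kappa=\pm dU$, the last term is a bounded shear and does not change the
determinant. If $\tilde\kappa=\kappa$, then \eqref{e:da} shows that
$|d\kappa(\zeta)|\le C|\omega(\zeta)|/U$ for all vectors $\zeta$. The last term is
then a small perturbation, provided $\rho_0$ is small. Thus
$e^UDg\sim\tilde\omega$, and $g$ has a Jacobian of fixed sign with respect to the
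coordinates $(U,\theta,a)$. The changes of variables
$(L,s)\mapsto(u,\kappa)\mapsto(U,a)$ have positive Jacobians, the first being
$\partial_s\kappa$. This proves the assertion about the sign.

The map $\tilde\omega$ is obtained from $\omega$ by a diagonal matrix with entries
between $e^{-\kappa}$ and $e^{(n-2)\kappa}$, and $e^\kappa\le U^\delta$. By
\eqref{e:par} we have $\mu\le CU$ and $1/\rho\le e^{U/2}$. Hence
$|Dg|\le CU^2e^{-U/2}\le C$.

Where $\tilde\kappa=\kappa$, \eqref{e:KH} holds by \eqref{e:omega}. On
$\{u\ge u_i\}$ we have $t\ge cu_i$, so this part of the integral is at most
$Cu_i^{2-n}\le C/u_i$. Where $\tilde\kappa<\kappa$, the diagonal matrix increases
each distortion by a factor of at most $e^{n^2\kappa}$, so that
\[
\K(g)\le CU^{n^3\delta}H^{n-1}=CU^{1/4}H^{n-1}.
\]
This happens only if $|U-U_l|<\delta u$ for some $l\ge i$. For fixed $s$ and $l$,
that confines $u$, and hence $L$, to an interval of length $Cu_l/U_l$. Since
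$t^{1-n}dt\le C\,dL$, the remaining part of the integral is at most
$C\sum_{l\ge i}u_lU_l^{-3/4}\le C/u_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
\emph{Step 1: a mapping which collapses the axis.}
Apply Lemma \ref{l:model} with $\kappa=\delta sL/(1-\delta s)$, so that
$u=L/(1-\delta s)$ and $\kappa=\delta su$. Call the resulting map $F$, and extend
it continuously by $0$ on the axis. For $i\ge1$ let
\[
D_i=\{|F|\le\eps_i\}=\{\rho\le r_i(s)\},\qquad\text{where }
L(r_i(s))=(1-\delta s)u_i .
\]
Then $|r_i'|\le C\nu(r_i)/\mu(r_i)\le C$. Since $\rho_0$ is small, we also have
$r_{i+1}<r_i/4$ and $\eps_{i+1}<\eps_i/4$. On the lateral boundary of $D_i$,
\begin{equation}\label{e:bdry}
F(r_i(s)\theta,s)=\eps_i\,G(\theta,a_i(s)),\qquad
a_i(s)=U_i\bigl(e^{(n-2)\delta su_i}-1\bigr).
\end{equation}

\emph{Step 2: an extension of these boundary values which omits $0$.}
We define $T_i:D_i\to\overline B_{\eps_i}\setminus\{0\}$. On the region
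$(1-\delta s)u_i\le L\le(1+s)u_i$ let $T_i=Q(L+\kappa,\kappa,\theta)$ with
\[
\kappa=\frac\delta{1+\delta}\bigl((1+s)u_i-L\bigr).
\]
Lemma \ref{l:model} applies in the interior of this region, and $u\ge u_i$ there.
On its outer boundary $u=u_i$ and $\kappa=\delta su_i$, so $T_i=F$. Denote its
inner boundary by $\rho=r^*(s)$. There $\kappa=a=0$, and by \eqref{e:G}
\[
T_i=e^{-U^*}(\theta,0),\qquad U^*=e^{(1+s)u_i}=\lambda(r^*).
\]
Let $\Pi$ be the inverse stereographic projection of the closed unit ball of
$\R^{n-1}$ onto $\Sph^{n-1}\cap\{z_{n-1}\le0\}$, so that $\Pi(\theta)=(\theta,0)$.
On the core $\rho\le r^*(s)$ put
\[
T_i(w,s)=e^{-U^*(s)}\,\Pi\bigl(w/r^*(s)\bigr).
\]
Then $T_i$ is locally Lipschitz and $0<|T_i|\le\eps_i$.

On the core, $dU^*=u_iU^*ds$ and $|(r^*)'|/r^*=u_iU^*/\mu(r^*)\le Cu_iU^*$. Hence
\[
e^{U^*}DT_i\sim\bigl(dw/r^*,\ u_iU^*ds\bigr),
\]
whose singular values are comparable to $(1,\dots,1,\nu(r^*))/r^*$. So
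$|DT_i|\le C$ there, and $\K(T_i)\le CH(r^*)^{n-1}\le CH^{n-1}$ by \eqref{e:KH}.
Together with Lemma \ref{l:model}, this gives
\begin{equation}\label{e:cost}
|DF|+|DT_i|\le C,\qquad\int_{D_i}\bigl(\K(F)+\K(T_i)\bigr)\,dx\le C/u_i .
\end{equation}

The Jacobian of $T_i$ has the same sign as that of $F$. Off the core this is part
of Lemma \ref{l:model}. To treat the core, let $M$ be the manifold obtained by
attaching the unit ball of $\R^{n-1}$ to $\Sph^{n-2}\times[0,\infty)$. The maps
$\Pi$ and $G$ combine to a map $M\to\Sph^{n-1}$ which is injective near the seam,
so its Jacobian has a single sign. The coordinates $(U,\theta,a)$ off the core and
$(U^*,w/r^*)$ on it combine to a continuous injection of $D_i$ into $\R\times M$,
which also has a single orientation. Hence the sign does not change across the
boundary of the core.

\emph{Step 3: the surgery.}
Rescale the embeddings of Section \ref{s:zorich} by setting
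\[
\Phi_i^\pm(w,s)=\bigl(r_i(s)\,h_\pm(w/r_i(s)),\,s\bigr),\qquad
\Theta_i^\pm(y)=\eps_i\,h_\pm(y/\eps_i).
\]
These maps preserve orientation. Their differentials, and those of their inverses,
are bounded independently of $i$. Define $F_i:D_i\to\overline B_{\eps_i}$ by
\[
F_i\circ\Phi_i^+=\Theta_i^+\circ F,\qquad F_i\circ\Phi_i^-=\Theta_i^-\circ T_i .
\]
The two definitions agree where both apply. Indeed, $F$ and $T_i$ have the boundary
values \eqref{e:bdry}, and for $\theta\in\Sph^{n-2}_-$ property (b) and
\eqref{e:G} give
\[
h_+(G(\theta,a))=h_-(RG(\theta,a))=h_-(G(R\theta,a)).
\]
The same properties show that $F_i=F$ on the lateral boundary of $D_i$. By (a) and
(c),
\begin{equation}\label{e:nest}
F_i=F\ \text{ on }D_{i+1},\qquad\{|F_i|\le\eps_{i+1}\}=D_{i+1}.
\end{equation}
Let $y_i=\Theta_i^-(0)$, so that $\eps_i/4<|y_i|<\eps_i$. This point is not in the
image of $\Theta_i^+$, and $T_i$ omits $0$. Therefore $F_i$ omits $y_i$.

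Now let $f=F$ on $\Omega\setminus D_1$, let $f=F_i$ on $D_i\setminus D_{i+1}$, and
let $f=0$ on the axis. Then $f$ is continuous, and off the axis it is locally
Lipschitz with bounded differential. Hence it is Lipschitz. Its Jacobian is a.e.\
nonzero and of one sign, which we make positive by replacing $s$ with $1-s$ if
necessary. By \eqref{e:cost},
\[
\int_\Omega\K(f)\,dx\le C\sum_{i\ge0}1/u_i<\infty .
\]
Finally, \eqref{e:nest} shows that $\eps_{i+1}<|f|\le\eps_i$ holds precisely on
$D_i\setminus D_{i+1}$, where $f=F_i$. So $f$ omits every $y_i$, and $y_i\to0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{t:main}]
Suppose that (iii) fails, so that $p,q\le n-1$ and $1/p+1/q\ge n/(n-1)$. Put
$q_1=\max\{q,1\}$ and define $p_1$ by $1/p_1+1/q_1=n/(n-1)$. Then
$1\le p_1,q_1\le n-1$, $p\le p_1$ and $q\le q_1$. The mapping given by Theorem
\ref{t:example} for $(p_1,q_1)$ has $K_I\in L^p$ and $K_O\in L^q$, and it is neither
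discrete nor open.
\end{proof}

\end{document}
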